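\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}

\begin{document}
\title{On cutoffs and cohomology vanishing for symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a line bundle, nef or not, on a conical symplectic resolution. When is its higher cohomology zero? We show that this is decided by one numerical condition for each wall of Namikawa's arrangement, extending Broer's theorem for the Springer resolution. We compute these conditions for all Nakajima quiver varieties, and deduce a vanishing theorem for non-nef line bundles on hyperk\"ahler manifolds of $K3^{[n]}$ type. The proofs use a geometric form of the numbers game with a cutoff.
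\end{abstract}
\maketitle

\section{Introduction}

Broer's vanishing theorem \cite[Theorem 2.4]{Br} determines the line bundles on the cotangent bundle of a flag variety which have no higher cohomology. They are those whose weight $\lambda$ satisfies
\begin{equation}\label{broer}
\langle\lambda,\alpha^\vee\rangle\geq-1\quad\text{for every positive root }\alpha .
\end{equation}
For dominant $\lambda$ the vanishing is a case of the Kawamata--Viehweg theorem. The force of Broer's result is that it finds the exact boundary, which lies outside the nef cone. Gashi and Schedler \cite{GS} showed that \eqref{broer} also describes the weights that can be made dominant in Mozes's numbers game with no amplitude falling below $-1$. Knutsen and Lopez \cite{KL} found the same inequalities for line bundles of positive square on a K3 surface, with effective $(-2)$-classes in place of roots. We extend this picture to symplectic varieties in general.

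Let $X$ be a conical symplectic resolution and put $\fh=H^2(X,\C)$. The universal Poisson deformation of $X$ has fibers $X_t$, $t\in\fh$, with $X_0=X$, and each line bundle $L$ on $X$ deforms to a line bundle $L_t$ on $X_t$. By Namikawa \cite{Na1}, the set of $t$ for which $X_t$ is not affine is a finite union of rational hyperplanes, the \emph{walls}. Write each wall as $H_\alpha=\ker\alpha$, where $\alpha$ is a primitive integral functional on $\operatorname{Pic}X$ which is positive on the ample cone. Let $\Delta_+$ be the set of these functionals. We abbreviate $\bigoplus_{i>0}H^i$ to $H^{>0}$, and similarly for direct images.

\begin{thm}\label{conical}
There are finite sets $\Sigma_\alpha\subset\Z_{<0}$, for $\alpha\in\Delta_+$, with the following properties.
\begin{enumerate}
\item[(i)] A line bundle $L$ has $H^{>0}(X,L)=0$ if and only if
\begin{equation}\label{cond}
L\cdot\alpha\in\Z_{\geq0}\cup\Sigma_\alpha
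\end{equation}
for all $\alpha\in\Delta_+$. More generally, $H^{>0}(X_t,L_t)=0$ if and only if \eqref{cond} holds for all $\alpha$ with $t\in H_\alpha$.
\item[(ii)] Suppose that, for very general $t\in H_\alpha$, the affinization map of $X_t$ contracts a divisor, with general reduced fiber $\ell$. Then \eqref{cond} says that $L\cdot\ell\geq-1$.
\end{enumerate}
\end{thm}

Thus the locus in $\fh$ where higher cohomology occurs is a union of walls. Each $\Sigma_\alpha$ can be computed at a very general point of its wall, where all complete curves are numerically proportional. For $X=T^*(G/B)$ every wall is as in (ii), with $\ell$ a coroot, and we recover \eqref{broer}.

For quiver varieties we determine the conditions completely. Let $Q$ be a quiver, possibly with loops, with vertex set $I$ and symmetric Cartan form $(\,,)$. Let $v\in\Z_{>0}^I$ be indivisible and in the fundamental region: $Q$ is connected and $(v,e_i)\leq0$ for all $i$. Let $\theta\in\Z^I$ satisfy $\theta\cdot v=0$ and $\theta\cdot a\neq0$ for all $0<a<v$, and let $X$ be the corresponding smooth quiver variety. Every Nakajima variety of positive dimension with generic stability has this form, after absorbing the framing and applying reflection functors \cite{CB1,Maf}. Each $\chi\in\Z^I$ with $\chi\cdot v=0$ gives a line bundle $L_\chi$, normalized so that $L_\theta$ is ample.

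Call $v=a+b$ \emph{admissible} if $a$ and $b$ are positive roots and $(a,b)\leq-2$. Its \emph{cutoff} is $c(a)=-(a,b)-1$, with one exception. If $a$ or $b$ is a multiple of a positive root $\delta$ with $(\delta,\delta)=0$ and $(\delta,v)=-1$, then $c(a)=-(a,b)$.

\begin{thm}\label{quiver}
We have $H^{>0}(X,L_\chi)=0$ if and only if $\chi\cdot a\geq-c(a)$ for every admissible decomposition $v=a+b$ with $\theta\cdot a>0$.
\end{thm}

The same cutoffs appear on compact varieties. Let $X$ be a projective hyperk\"ahler manifold of $K3^{[n]}$ type, $n\geq2$. Then $H^2(X,\Z)$, with the Beauville--Bogomolov form, is the orthogonal complement of a primitive vector $v$ of square $2n-2$ in Markman's extended lattice $(\widetilde\Lambda,\langle\,,\rangle)$ \cite[\S9]{Ma1}. In this setting, call $v=a+b$ admissible if $a,b\in\widetilde\Lambda$ are of type $(1,1)$, with $a^2,b^2\geq-2$ and $\langle a,b\rangle\geq2$. Put $c(a)=\langle a,b\rangle-1$, again with one exception. If $\Q a+\Q b$ contains some $w\in\widetilde\Lambda$ with $w^2=0$ and $\langle w,v\rangle=1$, put $c(a)=\langle a,b\rangle$.

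\begin{thm}\label{compact}
Let $h$ be an ample class, and let $L$ be a line bundle with $\langle L,L\rangle>0$ and $\langle L,h\rangle>0$. Suppose that $\langle L,a\rangle\geq-c(a)$ for every admissible decomposition with $\langle h,a\rangle>0$. Then
\[
H^{>0}(X,L)=0\qquad\text{and}\qquad h^0(X,L)=\binom{\frac12\langle L,L\rangle+n+1}{n}.
\]
\end{thm}

\begin{rem}
Two questions are left open. For an arbitrary symplectic resolution and a wall not covered by (ii), we do not show that $\Sigma_\alpha$ is an interval. In the compact case the cutoffs are optimal (Remark \ref{sharp}), but we do not prove the full converse of Theorem \ref{compact}.
\end{rem}

The idea of crossing one wall at a time goes back to \cite{Br}, and its combinatorics is that of \cite{GS}. Reduction to general points of walls is familiar from the study of quantizations \cite{BeL,Lo}. For GIT quotients, sufficient conditions for vanishing are due to Teleman and Halpern-Leistner \cite{Te,HL}, and to McGerty and Nevins \cite{MN} in the quantum setting; we use the former in \S4. The main new ingredient is Proposition \ref{purity}, which says that the obstruction to crossing a wall is always visible at its generic point.

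Section 2 collects preliminaries and sets up the game. Theorem \ref{conical} is proved in \S3, Theorem \ref{quiver} in \S4, and Theorem \ref{compact} in \S5.

\section{The wall-crossing game with and without cutoffs}

\subsection{Preliminaries on symplectic resolutions}

We work over $\C$. Let $f:X\to Z$ be a projective birational morphism, with $Z$ normal, $X$ smooth, and $K_X$ trivial. We use the following standard facts \cite{KM}.
\begin{enumerate}
\item[(F1)] $Z$ is Gorenstein with canonical singularities, and $R^{>0}f_*L=0$ if $L$ is $f$-nef.
\item[(F2)] $R\mathcal Hom(Rf_*L,\cO_Z)\cong Rf_*L^{-1}$, by Grothendieck duality.
\item[(F3)] A line bundle of degree zero on all contracted curves is trivial locally on $Z$. This follows from the base point free theorem, and also holds for analytic germs \cite{Nak}.
\end{enumerate}
If $X$ is symplectic, $f$ is called a \emph{symplectic resolution}. It is then semismall \cite[Lemma 2.11]{Ka}:
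\begin{enumerate}
\item[(F4)] A subvariety of $Z$ over which the fibers have dimension at least $d$ has codimension at least $2d$.
\end{enumerate}

A symplectic resolution $X\to Y$ is \emph{conical} if $Y$ is affine and there is a compatible $\C^\times$-action which contracts $Y$ to a point and scales the form with positive weight. We recall from \cite[\S2 and Main Theorem]{Na1} the structure of its universal Poisson deformation $\cX\to\fh$. This map is $\C^\times$-equivariant and factors through a normal affine cone $\cY$ with central fiber $Y$. The walls cut $H^2(X,\mathbb R)$ into chambers. For every chamber $C$ there is a projective resolution $\cX_C\to\cY$, with trivial canonical bundle and ample cone $C$. It is birational on each fiber over $\fh$, and an isomorphism away from the walls. The family $\cX_C\to\fh$ is smooth, and its fiber at $t$ has a symplectic form of class $t$. In particular,
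\begin{equation}\label{period}
t\cdot\Gamma=0\quad\text{for every complete curve }\Gamma\subset(\cX_C)_t .
\end{equation}
For the ample cone $C_0$ of $X$ we have $\cX_{C_0}=\cX$. A line bundle $L$ on $X$ extends uniquely to $\cL$ on $\cX$ (see \cite{BPW}). The $\cX_C$ agree in codimension one, so we may regard $\cL$ as a line bundle on each of them.

\subsection{The game}

Let $C$ and $C'$ be adjacent chambers, on the positive and negative sides of $H_\alpha$ respectively. A rational class in the interior of their common face is semiample on both models, and defines a flop
\begin{equation}\label{flop}
\cX_C\xrightarrow{\ f\ }\cZ\xleftarrow{\ f'\ }\cX_{C'}
\end{equation}
over $\cY$. The contracted curves are the complete curves with class in $\Q\alpha$. By \eqref{period}, $f$ and $f'$ are isomorphisms over $\fh\setminus H_\alpha$. Being birational on each fiber, they are small. Also by \eqref{period}, every complete curve over a very general point of $H_\alpha$ is contracted. Hence $\cZ\to\cY$ is an isomorphism over the generic point of $H_\alpha$.

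Fix $L$. The positions of our game are the chambers, and play starts at $C_0$. A \emph{move} passes from $C$ to $C'$ as above, provided that $L\cdot\alpha<0$. The game ends at a chamber whose closure contains $L$. A complete play therefore crosses each wall with $L\cdot\alpha<0$ exactly once, and crosses no other wall. For $T^*(G/B)$ this is the usual numbers game.

We call a move \emph{allowed} if $R^{>0}f_*\cL=0$. By (F3), for given $C$ and $C'$, this depends only on the amplitude $L\cdot\alpha$.

\begin{lemma}\label{move}
Consider a move from $C$ to $C'$ and an open set $U\subset\fh$. If the move is allowed, or if $U\cap H_\alpha=\emptyset$, then $H^i(\cX_C|_U,\cL)\cong H^i(\cX_{C'}|_U,\cL)$ for all $i$.
\end{lemma}
\begin{proof}
Since $f$ and $f'$ are small, $f_*\cL=f'_*\cL$. Since $\cL$ is $f'$-ample, $R^{>0}f'_*\cL=0$. Under either hypothesis, $R^{>0}f_*\cL$ vanishes over $U$ as well.
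\end{proof}

\section{The conical case}

\begin{prop}\label{purity}
In \eqref{flop}, suppose that $L\cdot\alpha<0$. Let $S$ be an irreducible component of the support of $R^{>0}f_*\cL$, and let $d$ be the dimension of the fiber of $f$ over its generic point. Then $S$ dominates $H_\alpha$ and has codimension $2d+1$ in $\cZ$.
\end{prop}

The proof plays semismallness against a cohomological version of the dimension estimate for flips \cite[Lemma 5-1-17]{KMM}.

\begin{proof}
Localize $\cZ$ at the generic point of $S$. We obtain a Gorenstein local ring, with maximal ideal $\fm$ and dimension $c=\operatorname{codim}S$. Let $d'$ be the dimension of the closed fiber of $f'$. Both $d$ and $d'$ are less than $c$. Put $M=f_*\cL=Rf'_*\cL$.

By (F2) and local duality, $H^j_\fm(Rf_*\cL)$ is the Matlis dual of $R^{c-j}f_*\cL^{-1}$. As $\cL^{-1}$ is $f$-ample, it vanishes for $j\neq c$. Let $i>0$ be minimal with $R^if_*\cL\neq0$, so that $i\leq d$. In the triangle
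\[
M\to Rf_*\cL\to\tau_{>0}Rf_*\cL
\]
the last term has cohomology of finite length. The long exact sequence of local cohomology thus gives an injection $R^if_*\cL\hookrightarrow H^{i+1}_\fm(M)$.

Now apply duality on the other side of the flop. It shows that $H^{i+1}_\fm(M)$ is the Matlis dual of $R^{c-i-1}f'_*\cL^{-1}$. This module is therefore nonzero, so $c-i-1\leq d'$. Hence
\begin{equation}\label{lower}
d+d'\geq c-1 .
\end{equation}

Let $e$ be the codimension in $\fh$ of the closure of the image of $S$. The image lies in $H_\alpha$, so $e\geq1$. For general $t$ in the image, $S_t$ has codimension $c-e$ in $\cZ_t$. Applying (F4) to $f_t$ and $f'_t$ (after normalizing the target) gives $2d\leq c-e$ and $2d'\leq c-e$. Together with \eqref{lower}, this forces $e=1$ and $c=2d+1$.
\end{proof}

The next lemma is the source of the number $-1$. It will also be used in the compact case.

\begin{lemma}\label{divisorial}
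Let $f:X\to Z$ be a symplectic resolution whose contracted curves are all numerically proportional. Suppose that $f$ contracts a prime divisor $E$, with general reduced fiber $\ell$. Then $E\cdot\ell=-2$, and $R^{>0}f_*L=0$ if and only if $L\cdot\ell\geq-1$. If $L\cdot\ell=-1$, then $Rf_*L\cong Rf_*(L(-E))$.
\end{lemma}
\begin{proof}
By the negativity lemma, $E$ is negative on some contracted curve, hence on all of them. So $E$ is the whole exceptional locus. By (F4), $f(E)$ has codimension two. Transversally to its general point, $f$ is the minimal resolution of a Du Val singularity. Therefore $E\cdot\ell=-2$ and $\chi(\cO_\ell)=1$.

If $L\cdot\ell\leq-2$, then $H^1(\ell,L)\neq0$, and this is a quotient of a stalk of $R^1f_*L$. If $L\cdot\ell\geq0$, apply (F1).

Suppose that $L\cdot\ell=-1$. For $j\geq1$, the bundle $L^{-1}(jE)$ is negative on contracted curves, so its sections over the preimage of any open set vanish on $E$. Hence $f_*L^{-1}=f_*(L^{-1}(jE))$ for all $j\geq0$, and $f_*L^{-1}$ is reflexive. By (F3), $L^2\cong\cO(E)$ locally on $Z$. So $f_*L^{-1}$ is the sheaf of a $\Q$-Cartier Weil divisor on a variety with canonical singularities. Such a sheaf is Cohen--Macaulay \cite[Corollary 5.25]{KM}. By (F1) and (F2),
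\[
R^if_*L=\mathcal Ext^i(f_*L^{-1},\cO_Z)=0\qquad(i>0).
\]
Finally, sections of $L$ vanish on $E$, and $L(-E)$ is $f$-ample. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conical}]
A chamber $C$ on the positive side of $H_\alpha$ can be joined to $C_0$ without crossing $H_\alpha$. Hence, over the generic point of $H_\alpha$, the map $f$ of \eqref{flop} coincides with $\cX\to\cY$. By Proposition \ref{purity}, a move across $H_\alpha$ is allowed if and only if $H^{>0}(\cX,\cL)$ vanishes over that generic point. So it does not matter where the wall is crossed. Define $\Sigma_\alpha$ to be the set of negative amplitudes for which the move is allowed. Call $H_\alpha$ \emph{forbidden} for $L$ if \eqref{cond} fails.

Let $U\subset\fh$ be the complement of the forbidden walls; it is affine. Play the game to its end, at a chamber $C$ where $\cL$ is nef. Lemma \ref{move} and (F1) give
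\[
H^{>0}(\cX|_U,\cL)=H^{>0}(\cX_C|_U,\cL)=0 .
\]
The Koszul resolution of a fiber then gives $H^{>0}(X_t,L_t)=0$ for all $t\in U$.

Conversely, let $H_\alpha$ be forbidden. The support of $H^{>0}(\cX,\cL)$ in $\cY$ has a component $S$ dominating $H_\alpha$, and $S$ is a cone. By Proposition \ref{purity} it has codimension $2d+1$, where $d$ is the generic dimension of the fibers of $\cX\to\cY$ over $S$. All fibers over $S$ have dimension at least $d$, so (F4) gives
\[
\dim(S\cap Y)\leq\dim X-2d=\dim S-\dim H_\alpha .
\]
Thus linear coordinates on $H_\alpha$ form part of a homogeneous system of parameters for $\C[S]$, and $S\to H_\alpha$ is surjective. Given $t\in H_\alpha$, choose $y\in S$ above it. Let $i>0$ be maximal with $H^i(\cX,\cL)_y\neq0$. The top cohomology commutes with restriction to the fiber, so $H^i(X_t,L_t)\neq0$ by Nakayama's lemma. This proves (i).

Now take $t\in H_\alpha$ very general. The affinization map of $X_t$ has a fiber $F$ of maximal dimension $k\geq1$. If $L\cdot\alpha=1$, then $L_t|_F$ is ample, so $H^k(F,L_t^{-m})\neq0$ for $m\gg0$. This group is a quotient of $H^k(X_t,L_t^{-m})$. Hence $\Sigma_\alpha$ is finite, by (i). Part (ii) follows from (i) and Lemma \ref{divisorial}, which applies to $X_t$ by \eqref{period}.
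\end{proof}

\section{The quiver case}

Let $V$ be the space of representations of the double of $Q$ of dimension $v$. Let $G=(\prod_iGL_{v_i})/\C^\times$, with moment map $\mu:V\to\fg^*$. For $\lambda\in\mathfrak z=\{\lambda\in\C^I:\lambda\cdot v=0\}$, put
\[
X_\lambda=\mu^{-1}(\lambda)^{\theta\text{-}ss}/G\longrightarrow\mathfrak M_\lambda=\mu^{-1}(\lambda)/\!/G .
\]
The variety $X=X_0$ is a conical symplectic resolution of its affinization. The family $X_\lambda$ is pulled back from the universal one along a linear map $\mathfrak z\to\fh$ (see \cite[\S2.1]{BeL} and \cite{BS}). For $a\in\Z^I$, write
\[
N(a)=-(a,v-a)=(a,a)-(a,v).
\]
Let $R_\lambda^+$ be the set of positive roots orthogonal to $\lambda$, and $P_\lambda$ the set of their nonempty sums. We need three known results.

\begin{enumerate}
\item[(Q1)] The points of $\mathfrak M_\lambda$ are the semisimple modules of dimension $v$ over the deformed preprojective algebra $\Pi^\lambda$. The dimension vectors of nonzero $\Pi^\lambda$-modules form $P_\lambda$. A vector $u\in P_\lambda$ is the dimension of a simple module if and only if $(a,u-a)\leq-2$ whenever $a,u-a\in P_\lambda$ \cite[Theorems 1.2, 3.3, 5.6]{CB1}.

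\item[(Q2)] Let $x=\bigoplus_jS_j^{\oplus v'_j}\in\mathfrak M_\lambda$, with the $S_j$ simple and distinct. Put $\iota(e_j)=\dim S_j$, and let $Q'$ be the quiver whose Cartan form is the pullback of $(\,,)$ by $\iota$. \'Etale locally at $x$, the map $X_\lambda\to\mathfrak M_\lambda$ is isomorphic to the map $X'_0\to\mathfrak M'_0$ for $(Q',v',\theta\circ\iota)$ near the origin. Under this isomorphism $L_\chi$ corresponds to $L_{\chi\circ\iota}$ (see \cite[\S4]{CB2}, \cite[\S2.1]{BeL}, \cite{BCS}). We call this the \emph{local model} at $x$.

\item[(Q3)] Suppose that no simple $\Pi^\lambda$-module has dimension $v$. Then, after reflections which identify the sets $R^+_\lambda$ and preserve the form, $v=u+m\delta$. Here $u$ and $\delta$ are nonnegative vectors orthogonal to $\lambda$, with disjoint supports, each having a coordinate equal to $1$. Moreover $(u,\delta)=-1$, and either $m=1$ or $\delta$ is an isotropic root. These are cases (II) and (III) of \cite[Theorem 8.1]{CB1}. That theorem applies because $v$ is in the fundamental region, and its case (I) is excluded because $v$ is indivisible.
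\end{enumerate}

The local models are conical. So $H^{>0}(X_\lambda,L_\chi)=0$ if and only if the same vanishing holds on every local model.

\begin{lemma}\label{roots}
Suppose that $N(a)>0$ whenever $a,v-a\in P_\lambda$, and that $|\chi\cdot a|\geq N(a)$ for some such $a$. Then this inequality holds for some $a$ with $a,v-a\in R^+_\lambda$.
\end{lemma}
\begin{proof}
First, if $\beta,\gamma$ are positive roots with $(\beta,\gamma)<0$, then $\beta+\gamma$ is a root. To see this, induct on the height. The sum has connected support, so it is either in the fundamental region or has $(\beta+\gamma,e_i)>0$ at a loop-free vertex $i$. In the second case apply $s_i$, unless one of the two roots, say $\beta$, equals $e_i$. If it does, then $(\gamma,e_i)=-1$ and $\beta+\gamma=s_i\gamma$.

Now choose $a$ as in the hypothesis with $N(a)$ minimal. Suppose that $a$ is not a root. Write $a=\sum_ja_j$ with $a_j\in R_\lambda^+$ and as few terms as possible. Then $(a_i,a_j)\geq0$ for $i\neq j$, so $N(a)\geq\sum_jN(a_j)$. Each $N(a_j)$ is positive, and hence smaller than $N(a)$. By minimality, $|\chi\cdot a_j|<N(a_j)$ for all $j$. Summing gives $|\chi\cdot a|<N(a)$, a contradiction. The same argument applies to $v-a$.
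\end{proof}

\begin{prop}\label{rankone}
Suppose that $N(a)\geq2$ for all $0<a<v$, and that $\chi$ is a negative rational multiple of $\theta$. Then $H^{>0}(X,L_\chi)=0$ if and only if $|\chi\cdot a|<N(a)$ for all $0<a<v$.
\end{prop}

\begin{proof}
Assume the inequalities. Let $\beta$ be a nontrivial one-parameter subgroup of $G$, and write $w_\beta(U)$ for the sum of its positive weights on a module $U$. We use the following form of the quantization theorem (\cite{Te}, \cite[Theorem 3.29]{HL}). Suppose that, for every $\beta$, all weights of $\beta$ on $U$ have absolute value less than $w_\beta(V)-w_\beta(\fg)$. Then
\[
H^{>0}(V^{\theta\text{-}ss},U\otimes\cO)^G=H^{>0}(V,U\otimes\cO)^G=0 .
\]

Lift $\beta$ to $\prod_iGL_{v_i}$. Let $a_k$ be the dimension vector of the part of $\bigoplus_i\C^{v_i}$ of weight at least $k$. Counting weights gives
\[
w_\beta(V)-2w_\beta(\fg)=\sum_{k\in\Z}N(a_k),\qquad |\langle\chi,\beta\rangle|\leq\sum_{k\in\Z}|\chi\cdot a_k| .
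\]
Terms with $a_k\in\{0,v\}$ vanish, and at least one other term occurs. The weights on $\bigwedge^j\fg$ have absolute value at most $w_\beta(\fg)$. So the theorem applies to $U=\bigwedge^j\fg\otimes\chi$ for every $j$. The group acts freely on $V^{\theta\text{-}ss}$, so $\mu$ is smooth there, and its Koszul complex resolves $L_\chi$ by these bundles. Thus $H^{>0}(X,L_\chi)=0$.

For the converse we induct on $\dim G$. Suppose that an inequality fails. By Lemma \ref{roots} with $\lambda=0$, it fails for a decomposition $v=a+b$ into roots. These are linearly independent, as $v$ is indivisible. Take $\lambda$ very general in $a^\perp\cap b^\perp$, and semisimple $\Pi^\lambda$-modules $M_a,M_b$ of dimensions $a,b$. The local model at $M_a\oplus M_b$ satisfies the hypotheses of the proposition, and the multiplicities of $M_a$ violate one of its inequalities. If its group is smaller than $G$, induction gives $H^{>0}(X_\lambda,L_\chi)\neq0$. Then $H^{>0}(X,L_\chi)\neq0$ by Theorem \ref{conical}.

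We may therefore assume that $M_a\oplus M_b$ is fixed by $G$ for every choice of $M_a$ and $M_b$. In such a module, loops act by scalars and all other arrows by zero. Hence $\lambda=0$, so $Q$ has two vertices. A vertex $i$ carrying a loop has $v_i=1$, since otherwise we could give the loop two eigenvalues. If $r$ edges join the two vertices, then
\[
4\leq N(e_1)+N(e_2)=(r-2)(v_1+v_2)+4,
\]
so $r\geq2$. There is thus a simple module of dimension $(1,1)$, and consequently neither $a$ nor $b$ has full support. As $a$ and $b$ are roots, it follows that $v=(1,1)$. Then $X$ is the product of $T^*\mathbb P^{r-1}$ with an affine space, and $L_\chi=\cO(-m)$ with $m=|\chi\cdot a|\geq N(a)=r$. This bundle has $H^{r-1}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quiver}]
Put $\Lambda=\{a\in\Z^I:\lambda\cdot a=0\}$. By Theorem \ref{conical}, $H^{>0}(X,L_\chi)=0$ if and only if $H^{>0}(X_\lambda,L_\chi)=0$ whenever $\Lambda$ has rank at most two. Indeed, the preimage in $\mathfrak z$ of a forbidden wall has codimension at most one, so it contains such a $\lambda$. Every decomposition of $v$ lies in some such $\Lambda$. It therefore suffices to fix $\lambda$ and show that $H^{>0}(X_\lambda,L_\chi)=0$ exactly when the inequalities hold for the admissible decompositions in $\Lambda$.

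If $\Lambda$ contains no vector $0<a<v$, then $X_\lambda$ is affine and there is nothing to prove. Otherwise $\chi|_\Lambda=r\theta|_\Lambda$ for some $r\in\Q$. If $r\geq0$, the inequalities hold and $L_\chi$ is nef on every local model. So assume $r<0$. The inequalities then read $|\chi\cdot a|\leq c(a)$.

Suppose first that there is a simple module of dimension $v$. By (Q1), $N(a)\geq2$ whenever $a,v-a\in P_\lambda$. Apply Proposition \ref{rankone} to all local models. It shows that the vanishing is equivalent to $|\chi\cdot a|<N(a)$ for all these $a$. By Lemma \ref{roots} it is enough to test decompositions into roots. None of these is exceptional, since the root $\delta$ would have $N(\delta)=1$. This is the required statement.

Otherwise write $v=u+m\delta$ as in (Q3), so that $\Lambda=\Z u\oplus\Z\delta$. By (Q1), a module of dimension $v$ has one composition factor of dimension $u$ and $m$ of dimension $\delta$. If $m=1$, the local models are affine spaces, and $\Lambda$ contains no admissible decomposition.

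If $m\geq2$, the local models are products of an affine space with $\prod_i\operatorname{Hilb}^{m_i}(\C^2)$, for the partitions $m=\sum_im_i$. On each factor $L_\chi$ is $\cO(-|\chi\cdot\delta|)$, where $\cO(1)$ has degree one on the general exceptional curve of the Hilbert--Chow map. By Lemma \ref{divisorial}, the vanishing is equivalent to $|\chi\cdot\delta|\leq1$. On the other hand, each admissible decomposition in $\Lambda$ has one part $j\delta$, with $2\leq j\leq m$ and cutoff $j$, and $j=m$ occurs. These give the same condition.
\end{proof}

\begin{rem}
For $T^*\!\operatorname{Gr}(k,w)$ with $2\leq2k\leq w$, there is one admissible decomposition up to order. The theorem says that $\cO(m)$ has no higher cohomology exactly when $m\geq-(w-2k+1)$. For $v=(1,\dots,1)$ on a connected graph without bridges, the admissible decompositions are the cuts into two connected pieces. The cutoff is then one less than the number of edges cut.
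\end{rem}

\section{Generalization to compact hyperk\"ahler manifolds}

Let $X$ be projective of $K3^{[n]}$ type. Consider the hyperplanes $a^\perp$, where $a\in\widetilde\Lambda\setminus\Z v$ is of type $(1,1)$, with $a^2\geq-2$ and $|\langle a,v\rangle|\leq v^2/2$. They form a locally finite arrangement in the positive cone, and the ample cone is one of its chambers \cite[Theorem 1]{BHT}. One part of every admissible decomposition is such a vector. In particular, the sign of $\langle h,a\rangle$ in Theorem \ref{compact} is nonzero and independent of the real ample class $h$. The hypothesis of that theorem is also unchanged if $v$ is replaced by $-v$.

Let $f:X\to\overline X$ be the birational contraction of an extremal ray. Let $\Lambda\subset\widetilde\Lambda$ be the orthogonal complement of $f^*H^2(\overline X,\Z)$. It contains $v$ and has signature $(1,1)$.

\begin{prop}\label{extremal}
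Let $L$ be negative on the curves contracted by $f$. Then $R^{>0}f_*L=0$ if and only if $|\langle L,a\rangle|\leq c(a)$ for every admissible decomposition $v=a+b$ in $\Lambda$.
\end{prop}

\begin{rem}\label{sharp}
Suppose that one of these inequalities fails, and let $A$ be ample on $\overline X$. For $j\gg0$, the bundle $L\otimes f^*A^j$ has nonzero higher cohomology, by the Leray spectral sequence. It has positive square, has the same pairings with $\Lambda$ as $L$, and satisfies all the inequalities of Theorem \ref{compact} coming from outside $\Lambda$. In this sense the condition attached to an extremal ray cannot be weakened.
\end{rem}

\begin{rem}
For $n=2$ the hypothesis of Theorem \ref{compact} concerns two kinds of classes $D\in\operatorname{Pic}X$ with $\langle h,D\rangle>0$. It requires $\langle L,D\rangle\geq-\operatorname{div}(D)$ when $D^2=-2$, and $\langle L,D\rangle\geq-4$ when $D^2=-10$ and $\operatorname{div}(D)=2$. Here $\operatorname{div}(D)$ is the positive generator of $\langle D,H^2(X,\Z)\rangle$.
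\end{rem}

\subsection{Proof of Proposition \ref{extremal}}

We first reduce to moduli spaces. Since $R^{>0}f_*\cO_X=0$, every class in $H^2(X,\Z)$ defines a unique analytic line bundle near each fiber of $f$. So the statement makes sense for every such class.

By \cite[Theorems 1.1 and 1.6]{BaL}, $\overline X$ has a locally trivial deformation, along which the resolution deforms, to the contraction of a Bridgeland moduli space on a K3 surface at a wall. The condition $R^{>0}f_*L=0$ is constant along this deformation. If $f$ is divisorial, this follows from Lemma \ref{divisorial}. If $f$ is small, the locally trivializing vector fields lift to the resolution by Hartogs's theorem, so the germs of $f$ do not change. In the small case we may also replace $(f,L)$ by $(f',L^{-1})$, where $f'$ is the flop. Indeed, by (F2) the condition says that the reflexive sheaf $f_*L^{-1}$ is Cohen--Macaulay, and this property passes to its dual.

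So let $X=M_{\sigma_+}(v)$, with $f$ induced by a generic stability condition $\sigma_0$ on a wall. We use the following results of Bayer and Macr\`i \cite[\S\S5, 6, 8]{BM}. Call a nonzero class in $\Lambda$ \emph{effective} if it is the class of a $\sigma_0$-semistable object with the phase of $v$. A class $u$ with $u^2\geq0$ is effective if and only if $\langle u,v\rangle>0$. If $u^2=-2$, exactly one of $\pm u$ is effective. Applying spherical twists, which preserve $\overline X$ and act on $\Lambda$ by reflections, we may assume that $\langle u,v\rangle\geq0$ for all effective $u$. Finally, if $\Lambda$ contains $w$ with $w^2=0$ and $\langle w,v\rangle=1$, then $f$ is a Hilbert--Chow morphism.

In the Hilbert--Chow case, $L\cdot\ell=-|\langle L,w\rangle|$. By Lemma \ref{divisorial}, the vanishing is equivalent to $|\langle L,w\rangle|\leq1$. We have $\Lambda=\Z v\oplus\Z w$. Write an admissible decomposition as $a=xv+yw$, $b=v-a$, where we may take $x\geq1$. If $x=1$, then $\langle a,b\rangle=-y$. If $x\geq2$, then $b^2\geq-2$ gives $(x-1)v^2+2y\geq-2$. Hence $a^2\geq x(v^2-2)$, and $2\langle a,b\rangle\leq6-v^2$. This forces $v^2=2$, $x=2$, $y=-2$, and again $\langle a,b\rangle=-y$. So every inequality reads $|\langle L,w\rangle|\leq1$. At least one occurs, namely for $b=2w$. This settles the case.

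Now assume that there is no such $w$. We claim that
\begin{equation}\label{two}
\langle a,b\rangle\geq2\quad\text{whenever $v=a+b$ with $a,b$ effective.}
\end{equation}
If $a^2<0$, then $\langle a,b\rangle=\langle a,v\rangle-a^2\geq2$, and similarly if $b^2<0$. Otherwise $a$ and $b$ are independent vectors in the closed positive cone of $\Lambda$. Then $\langle a,b\rangle>0$ and $\langle a,b\rangle^2>a^2b^2$. If $\langle a,b\rangle=1$, one of them would be a vector $w$ of the excluded kind. This proves \eqref{two}.

Let $\bigoplus_jE_j^{\oplus v'_j}$ be a $\sigma_0$-polystable object of class $v$. Near this point, $M_{\sigma_+}(v)\to M_{\sigma_0}(v)$ is analytically isomorphic to the map $X'_0\to\mathfrak M'_0$ of \S4 for the Ext-quiver with dimension vector $v'$ \cite{AS,Da}. The Cartan form of that quiver is the pullback of $-\langle\,,\rangle$ under the map $\iota$ sending $e_j$ to the Mukai vector of $E_j$. An integral ample class $h$ on $X$ is a determinant line bundle. It corresponds to $L_\theta$, where $\theta=\pm\langle h,\iota(\cdot)\rangle$ is the stability parameter and the sign is a fixed convention.

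On $\Lambda$ we have $\langle L,\cdot\rangle=r\langle h,\cdot\rangle$ with $r<0$. Thus $\chi=r\theta$ is integral, and $L$ corresponds to $L_\chi$ by (F3). By \eqref{two}, Proposition \ref{rankone} applies to every local model. We conclude that $R^{>0}f_*L=0$ if and only if
\begin{equation}\label{eff}
|\langle L,a\rangle|<\langle a,b\rangle\quad\text{whenever $v=a+b$ with $a,b$ effective.}
\end{equation}

If \eqref{eff} fails, apply Lemma \ref{roots} in a local model where it fails. We obtain a violation with $a^2,b^2\geq-2$, which is admissible.

Conversely, let $v=a+b$ be admissible in $\Lambda$. Then $\langle a,v\rangle=a^2+\langle a,b\rangle\geq0$, and likewise for $b$. If both pairings are positive, then $a$ and $b$ are effective. If, say, $\langle a,v\rangle=0$, then $a^2=-2$ and $\langle a,b\rangle=2$. Replacing $(a,b)$ by $(-a,v+a)$ if necessary makes both parts effective without changing the inequality. So \eqref{eff} implies all the inequalities of the proposition. \qed

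\subsection{Proof of Theorem \ref{compact}}

We play the game on $X$ itself. Induct on the number of hyperplanes of the arrangement that strictly separate $h$ from $L$. This number is finite, because the segment $[h,L]$ lies in the positive cone. If it is zero, then $L$ is nef and big, and Kawamata--Viehweg vanishing applies.

Otherwise choose the real ample class $h$ very general. The segment leaves the nef cone at a point $h_0$ in the interior of a facet. This facet defines a birational contraction $f:X\to\overline X$ of an extremal ray on which $L$ is negative. By the hypothesis and Proposition \ref{extremal}, $R^{>0}f_*L=0$.

If $f$ is small, let $f':X'\to\overline X$ be its flop, and let $L'$ be the transform of $L$. The variety $X'$ is smooth \cite{Na2} and of $K3^{[n]}$ type \cite{Hu}. As in Lemma \ref{move}, $Rf_*L\cong Rf'_*L'$. Let $\varphi$ be the induced isometry of $H^2$.

If $f$ contracts a divisor $E$, then $L\cdot\ell=-1$ by Lemma \ref{divisorial}. Put $X'=X$, $f'=f$, and $L'=L(-E)$. The same lemma gives $Rf_*L\cong Rf'_*L'$. Let $\varphi(x)=x+(x\cdot\ell)E$. This is the reflection in $E$, and it is a monodromy operator \cite{Ma2}.

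In both cases $H^i(X,L)\cong H^i(X',L')$ for all $i$, and $\varphi(L)=L'$. Moreover, $\varphi$ is a Hodge isometry given by parallel transport. It therefore extends to the extended lattices \cite[\S9]{Ma1}, and preserves admissible decompositions and their cutoffs, up to the sign of $v$.

Put $h_1=(1-\varepsilon)h_0+\varepsilon L$, for small $\varepsilon>0$. Then $\varphi(h_1)$ is ample on $X'$, since $h_0$ comes from an ample class on $\overline X$ and $L'$ is $f'$-ample. If $\langle h_1,a\rangle>0>\langle L,a\rangle$, then also $\langle h,a\rangle>0$. So $(X',L',\varphi(h_1))$ satisfies the hypothesis of the theorem, with fewer separating hyperplanes. The vanishing follows by induction. The formula for $h^0$ is then the Riemann--Roch formula of \cite{EGL}. \qed

\end{document}
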